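\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\zfc}{\mathrm{ZFC}}
\newcommand{\ad}{\mathrm{AD}}
\newcommand{\ch}{\mathrm{CH}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathfrak{A}}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Ult}{Ult}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\crit}{crit}

\title[Coding without Help]{Generic Coding without Help\\ over Models of Determinacy}
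\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a conjecture of Woodin: if $\ch$ holds and there is a measurable Woodin cardinal, then every subset of $\omega_1$ belongs to a model $L(B,\R)[G]$, where $B\subseteq\R$, $L(B,\R)\models\ad^+$, and $G$ is $\Col(\omega_1,\R)$-generic over $L(B,\R)$. In fact, for a cone of $X\subseteq\omega_1$, the model $L[X]$ is equal to such an extension. No iterability hypothesis is assumed. As applications, the ordinals $\Theta$ of these determinacy models are unbounded in $\omega_2$, and every subset of $\omega_1$ is generic over two determinacy models which cannot be amalgamated.
\end{abstract}

\maketitle

\section{Introduction}

No set forcing over $L(\R)$ adds $\R^\#$. For reals, Friedman and Hathaway \cite{FH} showed that obstacles of this kind vanish once outside help is allowed: given a countable transitive model $M$ and a real $a\notin M$, every real can be computed from $a$ and some generic over $M$. They went on to ask about subsets of $\omega_1$, with $L(\R)$ in place of $M$, and they compared their question with a conjecture of Woodin \cite[Section 10.6]{Woodin}. The conjecture says that \emph{no help is needed} if the ground model may range over the models of determinacy. We prove this conjecture, in the form stated in \cite{FH}.

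\begin{definition}
A \emph{determinacy model} is a model $L(B,\R)$ of $\ad^+$, where $B\subseteq\R$. Let $\PP=\Col(\omega_1,\R)$. A \emph{determinacy extension} is a model $M[G]$, where $M$ is a determinacy model and $G\in V$ is $\PP$-generic over $M$.
\end{definition}

Here is some context.
\begin{itemize}
\item[1)] If there is a determinacy extension, then $\ch$ holds.
\item[2)] When sharps exist, no single determinacy model can serve for all subsets of $\omega_1$, since $B^\#\notin L(B,\R)[G]$.
\item[3)] The familiar determinacy models need not suffice either. Suppose there is a proper class of Woodin cardinals and there are only $\aleph_1$ universally Baire sets, as happens after forcing with $\Col(\omega_1,2^{\mathfrak c})$. If $X\subseteq\omega_1$ codes all of them and $B$ is universally Baire, then $X$ codes $B^\#$, so $X\notin L(B,\R)[G]$.
\item[4)] The analogous statement for $\PP_{\max}$ is Woodin's axiom $(*)^{++}$. It fails in the standard models of Martin's Maximum \cite{WoodinStar}.
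\end{itemize}

Our main result gives the conjecture and more:

\begin{theorem}[Inversion Theorem]\label{main}
Assume $\ch$ and that there is a measurable Woodin cardinal. Then there is an $X_0\subseteq\omega_1$ such that $L[X]$ is a determinacy extension whenever $X\subseteq\omega_1$ and $X_0\in L[X]$. In particular, every subset of $\omega_1$, and every set of reals, belongs to a determinacy extension.
\end{theorem}

So, given a measurable Woodin cardinal, $\ch$ is \emph{equivalent} to the statement that every set of reals belongs to a determinacy extension.

The proof has two parts. One is a version of Martin's cone argument for games of length $\omega_1$. That determinacy of such games gives cone theorems for subsets of $\omega_1$ was noted by Taranovsky \cite{Tar}. The determinacy we use is Neeman's theorem \cite{Neeman}, whose hypothesis is the existence of a certain mouse $0^W$. We identify the winner of the relevant game by playing it in a different universe, which has the same $0^W$ and in which the conjecture holds for trivial reasons.

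The other part obtains $0^W$ from a measurable Woodin cardinal. This mouse is beyond the iterability results of \cite{NeemanWLW}. What is needed is an instance of the Unique Branch Hypothesis of Martin and Steel \cite{MS}, our Main Lemma (Lemma~\ref{mainlemma}). We know of no published proof of it, so we give one in full. Some restriction on the trees is necessary, by \cite{NS}. The device of placing small hulls of the earlier models of a tree inside a later model comes from \cite{MS}.

We give the applications first and then the proof. The substantial results quoted from the literature are displayed as Facts.

\section{Large $\Theta$ and amalgamation failure}

In this section assume $\ch$ and that there is a measurable Woodin cardinal. As usual, $\Theta^M$ is the least nonzero ordinal onto which $M$ has no surjection from $\R$.

\begin{cor}\label{theta}
For every $\gamma<\omega_2$ there is a determinacy model $M$ with $\Theta^M>\gamma$.
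\end{cor}
\begin{proof}
We may assume $\gamma\ge\omega_1$. Some determinacy extension $M[G]$ contains a surjection from $\omega_1$ onto $\gamma$. A name for it yields in $M$ a partial surjection from $\PP\times\omega_1$ onto $\gamma$, and $\R$ maps onto $\PP\times\omega_1$ in $M$.
\end{proof}

Woodin constructed pairs of divergent determinacy models in a forcing extension of a mouse (see \cite{Farah}). We find such pairs in $V$, over which any prescribed set is generic.

\begin{theorem}
For every $X\subseteq\omega_1$ there are determinacy extensions $M_0[G_0]$ and $M_1[G_1]$, both containing $X$, such that no inner model of $\ad$ includes $M_0\cup M_1$.
\end{theorem}
\begin{proof}
Let $H_0,H_1$ be mutually generic over $V$ for $\Col(\omega_1,\omega_2)$. Our hypotheses persist to $V[H_i]$. So $V[H_i]$ has a determinacy extension $L(B_i,\R)[G_i]$ which contains $X$ and a surjection from $\omega_1$ onto $\omega_2^V$. As in Corollary~\ref{theta}, $\Theta^{L(B_i,\R)}>\omega_2^V$, so $B_i\notin V$. By mutual genericity $B_i\notin V[H_{1-i}]$. Hence neither of $B_0,B_1$ is Wadge reducible to the other or to its complement.

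It remains to pull this situation back to $V$. In $V[H_0][H_1]$, take a transitive model of a large fragment of $\zfc$, of size $\aleph_1$, which contains $\R$, $X$, the $G_i$ and the $B_i^\#$. Fix a name for a copy of it with universe $\omega_1$. In $V$, take a decreasing $\omega_1$-sequence of conditions which decides the elementary diagram of the copy and the representatives of all reals and countable ordinals. The resulting structure is wellfounded, because each countable part of it is decided by a single condition. Its transitive collapse contains $X$ and all reals and countable ordinals, and so is correct about sharps. Thus $V$ has sets $B_i,G_i$ such that the models $L(B_i,\R)[G_i]$ are determinacy extensions containing $X$, and the $B_i$ are Wadge incomparable as above. Now apply Wadge's Lemma.
\end{proof}

\section{Proof of the Inversion Theorem}

Subsections \ref{s:tidy} to \ref{s:main} prove the Main Lemma, in $\zfc$. Subsection~\ref{s:mouse} produces $0^W$, and the last two subsections prove Theorem~\ref{main}.

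\subsection{Tidy trees}\label{s:tidy}

An iteration tree $\T$ on $V$ has a tree order $<_T$, transitive models $M_\xi$, extenders $E_\xi\in M_\xi$ with critical points $\kappa_\xi$, and embeddings $i_{\xi\zeta}$. We write $\zeta^*$ for the $T$-predecessor of $\zeta+1$, so that $M_{\zeta+1}=\Ult(M_{\zeta^*},E_\zeta)$.

\begin{definition}
$\T$ is \emph{tidy} iff there is a nondecreasing sequence of ordinals $\nu_\xi$ with the following properties, where $\lambda_\xi$ is the least inaccessible cardinal of $M_\xi$ above $\nu_\xi$.
\begin{itemize}
\item In $M_\xi$, the extender $E_\xi$ has length $\lambda_\xi$, we have $V_{\lambda_\xi}\subseteq\Ult(V,E_\xi)$, and $\kappa_\xi<\nu_\xi<\lambda_\xi<i_{E_\xi}(\kappa_\xi)$.
\item $\zeta^*$ is the least $\xi$ such that $\kappa_\zeta<\nu_\xi$.
\end{itemize}
Put $\eta_0=\omega$ and $\eta_\zeta=\sup_{\xi<\zeta}\nu_\xi$ for $\zeta>0$.
\end{definition}

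Let $i=i_{\zeta^*,\zeta+1}$. The elements of $M_{\zeta+1}$ have the form $i(f)(a)$, where $f\in M_{\zeta^*}$ has domain $V_{\kappa_\zeta}^{M_\zeta}$ and $a\in V_{\lambda_\zeta}^{M_\zeta}$. For $A\in V_{\kappa_\zeta+1}^{M_\zeta}$ we write $E_\zeta(A)=i(A)\cap V_{\lambda_\zeta}$. This set is computed in $M_\zeta$ from $E_\zeta$ and $A$.

\begin{lemma}\label{basic}
Let $\T$ be tidy.
\begin{itemize}
\item[1)] If $\xi<\zeta$, then $M_\xi$ and $M_\zeta$ have the same $V_{\lambda_\xi}$. The $\lambda_\xi$ are nondecreasing. If $\xi<_T\zeta$, then $\crit(i_{\xi\zeta})\ge\eta_\xi$.
\item[2)] If $\gamma$ is a limit node, then $\lambda_\xi<\eta_\gamma$ for all $\xi<\gamma$.
\item[3)] Every countable subset of $M_\zeta$ is included in the range of a function in $M_\zeta$ with domain $\eta_\zeta$. So every regular cardinal of $M_\zeta$ above $\eta_\zeta$ has uncountable cofinality in $V$.
\end{itemize}
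\end{lemma}
\begin{proof}
Part 1) is the usual induction. For 2), note that the critical points used along $[0,\gamma)_T$ increase strictly and are cofinal in $\eta_\gamma$. Given $\xi$, choose $\zeta\in(\xi,\gamma)$ with $\kappa_\zeta>\nu_\xi$. Since $\kappa_\zeta$ is inaccessible in $M_\zeta$, part 1) gives $\lambda_\xi\le\kappa_\zeta<\eta_\gamma$.

We prove 3) by induction. Consider elements $i(f_n)(a_n)$ of $M_{\zeta+1}$, for $n<\omega$. Cover the $f_n$ by the range of some $z\in M_{\zeta^*}$ with domain $\eta_{\zeta^*}\le\kappa_\zeta$. Cover the $a_n$ by the range of some $w:\eta_\zeta\to V_{\lambda_\zeta}$ in $M_\zeta$. Then $w\in M_{\zeta+1}$, and each given element has the form $i(z)(\iota)(w(\iota'))$ with $\iota,\iota'<\eta_\zeta$.

Now let $\gamma$ be a limit. For $\zeta+1<_T\gamma$ put $\ell_\zeta=i_{\zeta+1,\gamma}(\lambda_\zeta)$. Suppose $\ell_\zeta\ge\eta_\gamma$ and $\zeta+1<_T\xi+1<_T\gamma$. Then $i_{\zeta+1,\xi^*}(\lambda_\zeta)\ge\kappa_\xi$, since otherwise this ordinal is never moved again. Hence $i_{\zeta+1,\xi+1}(\lambda_\zeta)>\lambda_\xi$, and so $\ell_\zeta>\ell_\xi$. Therefore only finitely many $\ell_\zeta$ are $\ge\eta_\gamma$. For $\beta<_T\gamma$ beyond these, every element of $M_\gamma$ is $i_{\beta\gamma}(f)(a)$ for some $f\in M_\beta$ and $a\in V_{\eta_\gamma}^{M_\gamma}$. By 2), $V_{\eta_\gamma}$ has size $\eta_\gamma$ in $M_\gamma$. So 3) for $\gamma$ follows from 3) for $\beta$.
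\end{proof}

\subsection{Covering ranks}

The models of a tidy tree need not be closed under countable sequences. We will show that they retain the following trace of closure.

\begin{definition}
Let $M$ be an inner model of $\zfc$. A wellorder is \emph{$M$-fragmented} iff it is the union of an increasing $\omega$-sequence of suborders, its \emph{fragments}, each of which is in $M$. A function is \emph{$M$-covered} iff it is included in the union of countably many functions from $M$.

For wellorders $L,L'$, let $h_{L,L'}$ be the partial function sending a point of $L$ to the point of $L'$ of the same rank. We say $M$ \emph{covers ranks} iff $h_{L,L'}$ is $M$-covered for all $M$-fragmented $L,L'$.

If $M$ does not cover ranks, a \emph{critical pair} is a counterexample $(L,L')$ for which $\dom(h_{L,L'})$ has least order type.
\end{definition}

Of course $V$ covers ranks, and a composition of $M$-covered functions is $M$-covered. Call a family $\langle L_t:t\in J\rangle$ \emph{uniformly $M$-fragmented} iff fragments can be chosen so that for each $n$, the sequence of $n$-th fragments is in $M$.

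\begin{observation}\label{sums}
If $M$ covers ranks and $\langle L_t:t\in J\rangle$, $\langle L'_t:t\in J\rangle$ are uniformly $M$-fragmented, then $(t,u)\mapsto h_{L_t,L'_t}(u)$ is $M$-covered.
\end{observation}
\begin{proof}
Wellorder $J$ in $M$. Let $\Lambda$ be an additively indecomposable ordinal above all the order types involved. Compare the ordered sums $\sum_t(L_t+\Lambda)$ and $\sum_t(L'_t+\Lambda)$, in which every block has type $\Lambda$.
\end{proof}

For the rest of this subsection, $\A=(V_\theta^M,\in,\lhd)$ is a structure in $M$, where $\theta$ is uncountable and regular in $M$ and $\lhd$ is a wellorder. The sequences in the next definition need not be in $M$.

\begin{definition}
Let $B\subseteq\A$ and $\vec f,\vec f^*\in{}^\omega\A$. We say $\vec f^*$ \emph{imitates} $\vec f$ over $B$ iff for every $\vec y^*\in{}^\omega\A$ there is $\vec y\in{}^\omega\A$ such that $(\vec f,\vec y)$ and $(\vec f^*,\vec y^*)$ have the same type over $B$ in $\A$. A structure $Z\prec\A$ is \emph{rich over $B$} iff $B\subseteq Z$ and every $\vec f\in{}^\omega\A$ is imitated over $B$ by a member of ${}^\omega Z$.
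\end{definition}

\begin{lemma}\label{rich}
Let $\omega\le\nu<\theta$, and suppose every countable subset of $M$ is included in the range of a function in $M$ with domain $\nu$. Then there is a function in $M$ which assigns to each $B\in M$ with $\nu\subseteq B\subseteq\A$ a structure $Z$ rich over $B$, with $|Z|\le 2^{2^{|B|}}$ in $M$.
\end{lemma}
\begin{proof}
Work in $M$. For $z\in\A$, let $R(z)$ be the set of types over $B$ of the pairs $(z,w)$, for $w\in\A$. There are at most $2^{2^{|B|}}$ sets $R(z)$. Take $Z\prec\A$ of at most that size which includes $B$ and contains a representative $z$ of each of them.

Given $\vec f$, choose $z:\nu\to\A$ in $M$ and ordinals $\iota_n$ with $f_n=z(\iota_n)$. Note that $z\in\A$. Take $z^*\in Z$ with $R(z^*)=R(z)$, and put $f^*_n=z^*(\iota_n)$. Given $\vec y^*$, write $y^*_n=w^*(\iota'_n)$ in the same way. Choose $w$ so that $(z,w)$ and $(z^*,w^*)$ have the same type over $B$, and put $y_n=w(\iota'_n)$.
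\end{proof}

A countable set $\F$ of functions \emph{matches} the wellorders $L$ and $L'$ iff $\otp(L\cap Y)=\otp(L'\cap Y)$ for every countable $\F$-closed set $Y$.

\begin{observation}\label{match}\
\begin{itemize}
\item[1)] If $\bigcup\F$ includes an isomorphism from $L$ to $L'$ and its inverse, then $\F$ matches $L$ and $L'$.
\item[2)] If $\F$ matches $L$ and $L'$, then $\otp(L\cap Y)=\otp(L'\cap Y)$ for every $\F$-closed $Y$. In particular $\otp(L)=\otp(L')$.
\item[3)] Suppose $\vec f$ lists fragments of two wellorders and a family matching them, and $\vec f^*$ imitates $\vec f$. Then the corresponding entries of $\vec f^*$ are fragments of two wellorders and a family matching them.
\end{itemize}
\end{observation}
\begin{proof}
Part 1) is clear. If 2) fails for $Y$, then one of $L\cap Y$, $L'\cap Y$ is isomorphic to the part of the other below some point $v$. The same then holds for a countable subset of $Y$ which contains $v$ and is closed under $\F$, this isomorphism and its inverse. For 3), list a countable set closed under the starred functions as $\vec y^*$. The corresponding $\vec y$ lists an $\F$-closed set, and $y^*_n\mapsto y_n$ is an isomorphism for both orders.
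\end{proof}

\begin{lemma}\label{critical}
Let $(L,L')$ be a critical pair for $M$, let $h=h_{L,L'}$, and let $u\in\dom(h)$. Suppose $Z$ is rich over a set containing $u$ and the fragments of $L$ and $L'$. Then $h(u)\in Z$ and $h_{L\cap Z,L'\cap Z}(u)=h(u)$.
\end{lemma}
\begin{proof}
Let $v=h(u)$. By minimality, the isomorphism from $L_{<u}$ to $L'_{<v}$ and its inverse are covered by a countable $\F\subseteq M$. Cutting these functions down to the fragments, we may assume $\F\subseteq\A$. By richness and Observation~\ref{match}, there are $v^*\in L'\cap Z$ and $\F^*\subseteq Z$ such that $\F^*$ matches $L_{<u}$ and $L'_{<v^*}$. These orders then have the same type, so $v^*=v$. As $Z$ is $\F^*$-closed, $L_{<u}\cap Z$ and $L'_{<v}\cap Z$ have the same type too.
\end{proof}

\subsection{Terms and the Hull Lemma}\label{s:hull}

Fix a countable tidy tree whose last node $\gamma$ is a limit, and fix $\beta<_T\gamma$. We will build a rich hull at $\gamma$ which $M_\beta$ can compute in countably many pieces. It will be generated by all of $M_\beta$, up to a given rank, together with small parts of the earlier models.

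Let $\theta$ be a regular cardinal with $\T\in V_\theta$, let $\lhd$ wellorder $V_\theta$, and let $\A_\xi=i_{0\xi}(V_\theta,\in,\lhd)$. Fix countable sets $S_\xi\subseteq\A_\xi$ for $\xi\le\gamma$. We assume that for $\xi<\gamma$, the set $S_\xi$ contains $E_\xi$, $\eta_\xi$, and every $\kappa_\zeta$ with $\zeta^*=\xi$. Put
\[
C_\xi=V_{\nu_\xi}^{M_\xi}\ \text{ for }\xi<\beta,\qquad
C_\xi=V_{\lambda_\xi}^{M_\xi}\ \text{ for }\beta\le\xi<\gamma .
\]

For each $\xi\le\beta$ take countably many \emph{variables of sort $\xi$}, ranging over $\A_\xi$. A \emph{term at $\zeta$} is a function of finitely many variables with values in $\A_\zeta$. The terms are generated by four rules.
\begin{itemize}
\item[(T1)] A variable of sort $\xi$ is a term at $\xi$.
\item[(T2)] A function definable in $\A_\zeta$ without parameters, applied to terms at $\zeta$, gives a term at $\zeta$.
\item[(T3)] If $\tau$ is a term at $\xi<_T\zeta$, and all nodes in $(\xi,\zeta]_T$ are greater than $\beta$, then $i_{\xi\zeta}\circ\tau$ is a term at $\zeta$.
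\item[(T4)] If $\tau$ is a term at $\xi<\zeta$, and $\zeta\ge\beta$, then $\tau^\circ$ is a term at $\zeta$. Here $\tau^\circ$ agrees with $\tau$ when the value is in $C_\xi$, and is $\emptyset$ otherwise.
\end{itemize}
By induction on $\zeta$, every element of $\A_\zeta$ is a value of a term at $\zeta$. For each member of each $S_\zeta$, choose a term and values of its variables which produce it. Let $P_\xi$ be the countable set of values of sort $\xi$ so chosen. From now on we also allow the members of $P_\xi$ as constants in (T1). There are still only countably many terms, and each member of $S_\zeta$ is now a constant term at $\zeta$.

\begin{lemma}\label{elim}
Let $\beta\le\zeta\le\gamma$. For every formula $\varphi$ and terms $\vec\tau$ at $\zeta$, there are a formula $\varphi'$ and terms $\vec\tau\,'$ at $\beta$ such that, under every assignment,
\[
\A_\zeta\models\varphi(\vec\tau)\iff\A_\beta\models\varphi'(\vec\tau\,').
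\]
\end{lemma}
\begin{proof}
We use induction on $\zeta$. By (T2) it suffices to treat a single term.

Consider the step from $\zeta\ge\beta$ to $\zeta+1$. Let $i=i_{\zeta^*,\zeta+1}$ and $\kappa=\kappa_\zeta$. We claim that every term at $\zeta+1$ equals $i(\sigma)(\tau)$, where $\sigma$ is a term at $\zeta^*$ whose values are functions on $V_\kappa$, and $\tau$ is a term at $\zeta$ with values in $C_\zeta$. A term obtained by (T3) is the image under $i$ of a term at $\zeta^*$, so we can let the values of $\sigma$ be constant functions. A term obtained by (T4) is already a term at $\zeta$ with values in $C_\zeta$, so we can let $\sigma$ be the identity on $V_\kappa$. Rule (T2) preserves the required form, by pairing and \L o\'s's theorem. This proves the claim. Now
\[
\A_{\zeta+1}\models\varphi(i(\sigma)(\tau))\iff\tau\in E_\zeta(A),
\]
where $A=\{x\in V_\kappa:\A_{\zeta^*}\models\varphi(\sigma(x))\}$. Here $A$ is a term at $\zeta^*$. Its values are in $C_{\zeta^*}$, because $\kappa<\nu_{\zeta^*}$. So $A$ is a term at $\zeta$, and the right side is a formula about terms at $\zeta$.

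Now let $\zeta>\beta$ be a limit. Every term at $\zeta$ has the form $i_{\xi\zeta}\circ\tau$, with $\tau$ a term at $\xi$, for all large enough $\xi<_T\zeta$. For a term obtained by (T4) from the node $\xi_0$, this holds as soon as $\xi>\beta$ and $\eta_\xi\ge\lambda_{\xi_0}$, which happens by Lemma~\ref{basic}. The other cases are immediate. Then use the elementarity of $i_{\xi\zeta}$.
\end{proof}

The terms at $\beta$ are simple. They are obtained by (T2) from variables and constants of sort $\beta$ and from terms $\tau^\circ$, where $\tau$ is a definable function of variables and constants of a single sort $\xi<\beta$. So Lemma~\ref{elim} has the following consequence.
\begin{itemize}
\item[$(\dagger)$] The truth value of a formula about terms at $\gamma$ depends only on the values of the variables of sort $\beta$ and, for each $\xi<\beta$, on the type over $C_\xi\cup P_\xi$ of the values of the variables of sort $\xi$.
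\end{itemize}

Let $\xi<\beta$. By Lemma~\ref{basic}, $C_\xi\cup P_\xi$ is included in a set of size less than $\lambda_\xi$ in $M_\xi$. By Lemma~\ref{rich}, there are $X_\xi\prec\A_\xi$ rich over $C_\xi\cup P_\xi$ and a bijection $e_\xi:\mu_\xi\to X_\xi$ in $M_\xi$, with $\mu_\xi<\lambda_\xi$. Put $X_\beta=\A_\beta$.

Let $Z$ be the set of values of terms at $\gamma$, when the variables of each sort $\xi$ range over $X_\xi$. By (T2), $Z\prec\A_\gamma$. Composing a term at $\gamma$ with the maps $e_\xi$ gives a map $q:D\to Z$, where $D\in M_\beta$ is a finite product of ordinals $\mu_\xi$ and copies of $\A_\beta$. Call such a map a \emph{chart}.

\begin{lemma}[Hull Lemma]\label{hull}
Let $B=S_\gamma\cup i_{\beta\gamma}[\A_\beta]$.
\begin{itemize}
\item[1)] For every assignment $a$ there is an assignment $a^*$ into the sets $X_\xi$, with the same type as $a$ over $P_\xi$ in each sort $\xi$, such that the sequence of values of all terms at $\gamma$ under $a^*$ imitates over $B$ the sequence of their values under $a$. In particular, $Z$ is rich over $B$.
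\item[2)] For all charts $q_1,\dots,q_k$ and every formula $\varphi$,
\[
\{(d_1,\dots,d_k):\A_\gamma\models\varphi(q_1(d_1),\dots,q_k(d_k))\}\in M_\beta.
\]
\end{itemize}
\end{lemma}
\begin{proof}
1) Let $a^*$ agree with $a$ on sort $\beta$. For $\xi<\beta$, let the values of sort $\xi$ under $a^*$ lie in $X_\xi$ and imitate those under $a$ over $C_\xi\cup P_\xi$. Given $\vec y^*$, write its entries as values of terms in new variables, under an assignment $w^*$. Choose $w$ equal to $w^*$ on sort $\beta$, so that for each $\xi<\beta$ the sort $\xi$ parts of $(a,w)$ and $(a^*,w^*)$ have the same type over $C_\xi\cup P_\xi$. Let $\vec y$ list the values of the same terms under $w$. The members of $B$ are values of terms whose only variables have sort $\beta$. So $\vec y$ is as required, by $(\dagger)$. Richness follows, since any countably many elements of $\A_\gamma$ are values of terms under a single assignment.

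2) If $\tau$ is a term at $\xi<\beta$, then the composition of $\tau^\circ$ with $e_\xi$ is a function in $M_\xi$ from a finite power of $\mu_\xi$ to $C_\xi$. It has rank less than $\lambda_\xi$, so it is in $M_\beta$. Now use Lemma~\ref{elim} and the description of the terms at $\beta$.
\end{proof}

Part 2) lets us copy $Z$ into $M_\beta$. List the charts as $q_n$ for $n<\omega$, with $q_0=i_{\beta\gamma}\restriction\A_\beta$, and wellorder the domain of each in $M_\beta$. For $u\in Z$ let $\tilde u$ be the lexicographically least pair $(n,d)$ with $q_n(d)=u$. For each $n$, the set $\tilde Z_n$ of those $\tilde u$ with first coordinate at most $n$ is in $M_\beta$. So is the relation induced on $\tilde Z_n$ by any relation definable in $\A_\gamma$ from parameters in $Z$. In particular, if the fragments of $L$ are in $Z$, then $u\mapsto\tilde u$ copies $L\cap Z$ to an $M_\beta$-fragmented wellorder $\tilde L$.

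\subsection{The Main Lemma}\label{s:main}

\begin{lemma}\label{cover}
Every model of a countable tidy tree covers ranks.
\end{lemma}
\begin{proof}
Suppose not, and consider the first model which fails. It is not $M_0=V$. Let $(L,L')$ be a critical pair for it, and let $h=h_{L,L'}$. We show that $h$ is covered after all.

\emph{Case 1: the model is $M_\gamma$ with $\gamma$ a limit.} Cut the tree off at $\gamma$. Choose $\theta$ large and put the fragments of $L$ and $L'$ into $S_\gamma$. Fix $\beta<_T\gamma$ and form $Z$ as in Subsection~\ref{s:hull}. Let
\[
h_\beta=\{(x,y):h(i_{\beta\gamma}(x))=i_{\beta\gamma}(y)\}.
\]
By Lemmas \ref{hull} and \ref{critical}, if $h_\beta(x)=y$ then $h_{\tilde L,\tilde L'}(0,x)=(0,y)$. Since $M_\beta$ covers ranks, $h_\beta$ is included in the union of some functions $f_{\beta,n}\in M_\beta$, for $n<\omega$. Every pair in $h$ is in the range of some $i_{\beta\gamma}$. So the countably many functions $i_{\beta\gamma}(f_{\beta,n})$ cover $h$.

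\emph{Case 2: the model is $M=M_{\zeta+1}$.} Let $\nu=\nu_\zeta=\eta_{\zeta+1}$ and $\lambda=\lambda_\zeta$. By Lemma~\ref{basic}, there is $p\in M$ with domain $\nu$ such that the $n$-th fragments of $L$ and $L'$ are $p(\iota_n)$ and $p(\iota'_n)$, for some $\iota_n,\iota'_n$. Take $\A=(V_\theta^M,\in,\lhd)$ containing $p$. For $u\in\A$, let $Z_u$ be the structure given by Lemma~\ref{rich} for $\nu\cup\{p,u\}$. Let $\pi_u:Z_u\to Q_u$ be the transitive collapse, and put
\[
t(u)=(Q_u,\pi_u(p),\pi_u(u)).
\]
These assignments are in $M$, and the range $J$ of $t$ is in $V_\lambda^M=V_\lambda^{M_\zeta}$.

For $s=(Q,\bar p,\bar u)\in J$, let $L_s=\bigcup_n\bar p(\iota_n)$ and $L'_s=\bigcup_n\bar p(\iota'_n)$, and let $g(s)=h_{L_s,L'_s}(\bar u)$ when this is defined. If $s=t(u)$, then $\pi_u$ maps $L\cap Z_u$ and $L'\cap Z_u$ isomorphically onto $L_s$ and $L'_s$. So by Lemma~\ref{critical},
\[
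h(u)=\pi_u^{-1}(g(t(u)))\quad\text{for all }u\in\dom(h).
\]
By Observation~\ref{sums}, $g$ is $M_\zeta$-covered. The covering functions can be cut down to have rank less than $\lambda$, and then they are in $M$. Thus $g$, and with it $h$, is $M$-covered.
\end{proof}

\begin{lemma}[Main Lemma]\label{mainlemma}
A countable tidy tree of limit length has at most one cofinal wellfounded branch.
\end{lemma}
\begin{proof}
Let $\T$ have length $\gamma$, and suppose $b\ne c$ are cofinal wellfounded branches. Adding either branch to $\T$ gives a tidy tree, so Lemmas \ref{basic} and \ref{cover} apply to $M_b$ and to $M_c$. Let $\rho=\eta_\gamma$. The two models have the same $V_\rho$. So a wellorder of $\rho$ which belongs to one of them is fragmented over the other.

We first note that $(\rho^+)^{M_b}=(\rho^+)^{M_c}$. If, say, the first were smaller, then $M_c$ would have a wellorder of $\rho$ of type $(\rho^+)^{M_b}$. Its rank function would be $M_b$-covered, so $(\rho^+)^{M_b}$ would have countable cofinality, contrary to Lemma~\ref{basic}. Call the common value $\Omega$.

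Choose $\beta=\zeta+1\in b-c$, and let $\alpha=\max(c\cap\beta)$. Take $\beta$ so large that $\rho$ is in the ranges of $i_{\zeta^*b}$ and $i_{\alpha c}$. Write $\rho=i_{\beta b}(\rho_\beta)=i_{\alpha c}(\rho_\alpha)$, and let $\Omega_\beta$ and $\Omega_\alpha$ be the corresponding preimages of $\Omega$. The preimage of $\rho$ in $M_{\zeta^*}$ is at least $\kappa_\zeta$, so
\[
\rho_\beta>\lambda_\zeta\ge\lambda_\alpha\quad\text{and}\quad\rho_\beta>\eta_\beta.
\]
The embeddings of the tree are continuous at successor cardinals. So both $i_{\beta b}[\Omega_\beta]$ and $i_{\alpha c}[\Omega_\alpha]$ are cofinal in $\Omega$.

Apply Subsection~\ref{s:hull} to $\T$ extended by $b$, with this $\beta$ and with $\rho_\alpha\in P_\alpha$. For a wellorder $z\in M_\alpha$ of $\rho_\alpha$, let $W_z=i_{\alpha c}(z)$. For $\xi\in c$ above $\beta$,
\[
W_z\restriction\eta_\xi=i_{\alpha\xi}(z)\restriction\eta_\xi .
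\]
Since $\beta\notin c$, all nodes of $c$ above $\alpha$ are greater than $\beta$. So the right side is a term at $\xi$ in a variable $z$ of sort $\alpha$, by (T3) and (T2). Its values are in $C_\xi$, so by (T4) it is a term at $\gamma$. Letting $\xi$ run through a cofinal $\omega$-sequence in $c$, we get fragments of $W_z$ which are given by terms at $\gamma$.

Let $J$ be the set of $\iota<\mu_\alpha$ such that $e_\alpha(\iota)$ is a wellorder of $\rho_\alpha$. Then $J\in M_\beta$. Define two partial functions on $J$:
\begin{align*}
r(\iota)&=\text{the ordinal $v\in Z$ with }\otp(v\cap Z)=\otp(W_{e_\alpha(\iota)}\cap Z),\\
s(\iota)&=\text{the least $\chi<\Omega_\beta$ with }i_{\beta b}(\chi)>r(\iota).
\end{align*}

\emph{The function $s$ is $M_\beta$-covered.} By part 2) of the Hull Lemma, the copies of the orders $W_{e_\alpha(\iota)}\cap Z$ under $u\mapsto\tilde u$ are uniformly $M_\beta$-fragmented. The copy of the ordinals of $Z$ is also $M_\beta$-fragmented. Add a top point to each of the former and apply Observation~\ref{sums}. This shows that $\iota\mapsto\widetilde{r(\iota)}$ is $M_\beta$-covered. The function sending $\tilde v$ to the least $\chi<\Omega_\beta$ with $i_{\beta b}(\chi)>v$ is $M_\beta$-covered as well, since its restriction to each $\tilde Z_n$ is in $M_\beta$.

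\emph{The range of $s$ is cofinal in $\Omega_\beta$.} Let $\chi<\Omega_\beta$. Choose $z$ so that $v=\otp(W_z)$ satisfies $i_{\beta b}(\chi)<v<\Omega$. Since $M_b$ covers ranks, some countable $\F\subseteq\A_\gamma$ matches $W_z$ and $v$. Take an assignment which gives our variable of sort $\alpha$ the value $z$, and under which $v$ and the members of $\F$ are values of terms. By part 1) of the Hull Lemma and Observation~\ref{match}, there are a wellorder $z^*\in X_\alpha$ of $\rho_\alpha$, an ordinal $v^*\in Z$ and a family $\F^*\subseteq Z$ such that
\[
i_{\beta b}(\chi)<v^*<\Omega\quad\text{and}\quad\F^*\text{ matches $W_{z^*}$ and $v^*$}.
\]
As $Z$ is $\F^*$-closed, $\otp(W_{z^*}\cap Z)=\otp(v^*\cap Z)$. So if $z^*=e_\alpha(\iota)$, then $r(\iota)=v^*$, and $s(\iota)$ is defined and greater than $\chi$.

Finally, $\mu_\alpha<\lambda_\alpha<\Omega_\beta$, and $\Omega_\beta$ is regular in $M_\beta$. So each partial function from $J$ to $\Omega_\beta$ in $M_\beta$ is bounded. The two properties of $s$ now show that $\Omega_\beta$ has countable cofinality. Since $\Omega_\beta>\eta_\beta$, this contradicts Lemma~\ref{basic}.
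\end{proof}

\subsection{The mouse $0^W$}\label{s:mouse}

Tidy trees are plus two and $2^{\aleph_0}$-closed in the sense of \cite{MS}, so the following applies.

\begin{fact}[Martin and Steel {\cite[Section 5]{MS}}]\label{ms}
Let $\T$ be a countable tidy tree such that for every limit node $\gamma$, the only cofinal wellfounded branch of $\T\restriction\gamma$ is $[0,\gamma)_T$. If $\T$ has limit length, then it has a cofinal wellfounded branch. If $\T$ has successor length, then every ultrapower which would extend it tidily by one step is wellfounded.
\end{fact}

\begin{cor}\label{coarse}
Let $\mu$ be an infinite cardinal. Choosing the unique cofinal wellfounded branch is an iteration strategy for tidy trees on $V$ which have length less than $\mu^+$ and critical points above $\mu$.
\end{cor}
\begin{proof}
Let $g$ be $\Col(\omega,\mu)$-generic. Such a tree induces a countable tidy tree on $V[g]$, with models $M_\xi[g]$. Apply the Main Lemma and Fact~\ref{ms} in $V[g]$. The unique branch is in $V$ by homogeneity.
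\end{proof}

We use Mitchell--Steel premice \cite{FSIT}, and iterability refers to normal trees. Call a premouse \emph{W-active} iff it has a top extender whose critical point is Woodin in it. Then $0^W$ is the least sound $(\omega_1+1)$-iterable W-active premouse. It projects to $\omega$, so it and its iteration strategy are unique, and by \cite{Stacks} it is also iterable for stacks. If $\mu\ge\omega_1$ and some W-active premouse is $\mu^+$-iterable, then $0^W$ exists and is $\mu^+$-iterable: take the $\Sigma_1$ hull of $\emptyset$ in the least W-active initial segment.

Let $\delta$ be Woodin and let $\omega_1\le\mu<\delta$. Run the backgrounded construction of \cite[\S11]{FSIT} in $V_\delta$. Admit an extender $F$ only if it has a background extender with critical point above $\mu$ whose strength is at least the first inaccessible above $\nu(F)$. Stop if a W-active level is reached.

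The procedure of \cite[\S12]{FSIT} lifts a normal tree on a premouse embedded in a level of this construction to a tree on $V$ with the same tree order. If $F$ is the $\xi$-th extender of the normal tree, let $\nu_\xi$ be the strict supremum of the pointwise image of $\nu(F)$ under the lifting map followed by the resurrection map. Only generators below $\nu_\xi$ are used to define the next lifting map, so we may cut the background extender down to the first inaccessible above $\nu_\xi$. The later lifting maps agree with this composite map below $\nu(F)$, so the lifted tree is tidy. Thus Corollary~\ref{coarse} supplies the iterability hypothesis of the following standard result.

\begin{fact}[Mitchell and Steel {\cite[\S\S11, 12]{FSIT}}]\label{background}
Suppose $V$ has an iteration strategy for the lifted trees of length less than $\mu^+$. Then:
\begin{itemize}
\item[a)] The construction does not break down. (That normal iterability suffices here is due to Schlutzenberg \cite{FSNI}.)
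\item[b)] Every premouse which embeds elementarily into a level is $\mu^+$-iterable.
\item[c)] If the construction does not stop, it gives a last level $\N$ of height $\delta$. For every $A\subseteq\delta$ whose proper initial segments are in $\N$, some $\kappa<\delta$ is ${<}\delta$-$A$-strong, as witnessed by extenders in $\N$.
\end{itemize}
\end{fact}

\begin{proposition}\label{zeroW}
If $\delta$ is a measurable Woodin cardinal, then $0^W$ exists and is $\mu^+$-iterable for every $\mu<\delta$.
\end{proposition}
\begin{proof}
Fix a cardinal $\mu$ with $\omega_1\le\mu<\delta$, and run the construction. If it stops, we are done. Otherwise $\N$ has no W-active initial segment, and we take a sharp in the usual way.

Let $U$ be a normal measure on $\delta$. By c), $\delta$ is Woodin in $j_U(\N)$. So there is an $I\in U$ consisting of Woodin cardinals of $\N$ which are indiscernible in $\N$ over smaller parameters. Let $K$ be the transitive collapse of the hull in $\N$ of the first $\mu^+$ elements of $I$. By b), $K$ is $\mu^+$-iterable. As in Silver's analysis of $0^\#$, the indiscernibles collapse to a club $\langle\theta_\alpha:\alpha<\mu^+\rangle$. The shift $\theta_\alpha\mapsto\theta_{1+\alpha}$ induces a map $j:K\to K$, which is the ultrapower map by a $K$-measure on $\theta_0$. Let $R$ be $K$ cut at $(\theta_0^{++})^K$, with the extender derived from $j$ on top. Then $R$ is a W-active premouse. We check that it is $\mu^+$-iterable.

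Consider a normal tree on $R$, with models $R_\xi$. If there is no drop on the way to $\xi$, let $\theta^\xi$ be the critical point of the top extender of $R_\xi$. The largest cardinal of $R_\xi$ is the successor of $\theta^\xi$, and no proper initial segment of $R_\xi$ is W-active. So an extender applied to $R_\xi$ without a drop is either the top extender of a nondropping model or has critical point below $\theta^\xi$. By induction, $\nu(F)\le\theta^\xi$ for every extender $F$ used before stage $\xi$. So the top extender of $R_\xi$, if used, is applied to $R_\xi$ itself. Call such a step a \emph{top step}.

Replace each top step by a step at which nothing is done. This gives a padded normal tree on $K$ with the same tree order, with models $K_\xi$ and embeddings $k_{0\xi}$. The following is maintained by induction. If there is a drop on the way to $\xi$, then $R_\xi=K_\xi$. Otherwise, let $\alpha$ be the order type of the set of top steps on the way to $\xi$. Then $K_\xi$ is generated by the ordinals below $k_{0\xi}(\theta_\alpha)$ and the indiscernibles $k_{0\xi}(\theta_{\alpha'})$ for $\alpha'\ge\alpha$, and $R_\xi$ is obtained from $K_\xi$ and these indiscernibles as $R$ was from $K$. Indeed, a top step just discards the first indiscernible. An ultrapower with critical point below the first indiscernible commutes with the shift. At limits we use that $k_{0\xi}$ is continuous at each $\theta_{\alpha'}$ with $\alpha'\ge\alpha$. So the strategy for $K$ induces one for $R$.
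\end{proof}

\subsection{A universe where the conjecture is trivial}

\begin{fact}[Schlutzenberg {\cite[Section 7]{Stacks}}]\label{ub}
Let $\delta$ be inaccessible. Suppose a sound premouse projects to $\omega$ and is $\mu^+$-iterable for all $\mu<\delta$. Then its strategy for countable trees is ${<}\delta$-universally Baire, and in every generic extension by a poset of size less than $\delta$, the reinterpreted set is again a strategy.
\end{fact}

The trees witnessing this come from the description in \cite{Stacks} of the extended strategy: a tree in the extension follows it iff it embeds into a tree of the ground model which follows the original strategy.

\begin{fact}[Woodin, see \cite{Steel}; Solovay \cite{Solovay}]\label{dm}
Let $\delta$ be an inaccessible limit of Woodin cardinals and of ${<}\delta$-strong cardinals, and let $H$ be $\Col(\omega,{<}\delta)$-generic. The derived model $D=L(\R^*,\mathrm{Hom}^*)$ has the same reals as $V[H]$, contains the reinterpretation of every ${<}\delta$-universally Baire set of $V$, and satisfies $\ad^+$ and $\ad_\R$. Consequently, in $D$ every set of reals has a sharp and there is a normal fine measure on the countable subsets of $H(\omega_1)$.
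\end{fact}

\begin{proposition}\label{W}
Suppose there is a measurable Woodin cardinal. Then some generic extension of $V$ has an inner model $W$ of $\zfc+\ch$ in which
\begin{itemize}
\item[1)] every subset of $\omega_1$ belongs to a determinacy extension and has a sharp;
\item[2)] the $0^W$ of $V$ is $(\omega_1+1)$-iterable.
\end{itemize}
\end{proposition}
\begin{proof}
A measurable Woodin cardinal satisfies the hypothesis of Fact~\ref{dm}. Work in $D$. By Proposition~\ref{zeroW} and Fact~\ref{ub}, there is a strategy $\Sigma$ for countable trees on $0^W$. Let $\mathcal U$ be the normal fine measure, let $S=\{(B,x):B\subseteq\R,\ x\in B^\#\}$, and let
\[
W_0=L(\R)[\Sigma,\mathcal U,S].
\]
Since $\ad^+$ passes to inner models containing all the reals, $L(B,\R)$ is a determinacy model for every set of reals $B\in W_0$. In $W_0$ every set is an image of $\alpha\times\R$ for some ordinal $\alpha$. So $W_0$ satisfies $\mathrm{DC}$. Let $G$ be $\PP$-generic over $W_0$, and let $W=W_0[G]$. Then $W$ has no new reals and satisfies $\zfc+\ch$.

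Let $\dot Y\in W_0$ name a subset $Y$ of $\omega_1$. Code $\{(p,\alpha):p\Vdash\alpha\in\dot Y\}$ by a set of reals $B\in W_0$. Then $Y\in L(B,\R)[G]$. Also $B^\#\in W_0$, so $Y^\#$ exists in $W$. This gives 1).

For 2), let $\dot\T$ name a tree of length $\omega_1$ which follows $\Sigma$. It suffices to find a cofinal branch in $W$, since such a branch is automatically wellfounded. Work in $W_0$. By normality, for $\mathcal U$-almost every $\sigma$, the set $\sigma\cap\omega_1$ is a limit ordinal, and for each $\xi$ below it the conditions deciding $\dot\T\restriction\xi$ are dense in $\PP\cap\sigma$. For such $\sigma$, comeager many filters $g$ on $\PP\cap\sigma$ determine a tree $\T_g$ of length $\sigma\cap\omega_1$ which follows $\Sigma$. Let $A$ be the set of pairs $(p,\xi)$ such that for almost every $\sigma$,
\[
\xi\in\Sigma(\T_g)\text{ for comeager many }g\text{ containing }p.
\]

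Fix $p_0$ and $\xi_0$. All sets of reals have the Baire property. So for almost every $\sigma$ there is a pair $(p,\xi)\in\sigma$, with $p\le p_0$ and $\xi\ge\xi_0$, which satisfies the displayed condition. By normality, one such pair is in $A$. Thus
\[
\{\xi:(\exists p\in G)\,(p,\xi)\in A\}
\]
is cofinal in $\omega_1$. It is also a chain in the tree order. To see this, take $p\in G$ such that $(p,\xi),(p,\xi')\in A$ and $p$ decides $\dot\T$ past $\xi$ and $\xi'$. For suitable $\sigma$ and $g\ni p$, both nodes lie on the branch $\Sigma(\T_g)$, so $p$ forces them to be comparable. The downward closure of this chain is the required branch.
\end{proof}

\subsection{Proof of the Inversion Theorem}

We recall Neeman's games, in the case we need. Fix pairwise disjoint stationary sets $S_a\subseteq\omega_1$, for $a\in[\omega_1]^{<\omega}$. Call a pair $\alpha<\beta$ \emph{relevant} iff $\alpha\in S_\emptyset$ and $\beta\in S_{\{\alpha\}}$. Let $\varphi$ be a formula with two free variables. In the game $G(\vec S,\varphi)$, Players I and II alternate natural numbers to produce $r:\omega_1\to\omega$. Player I wins iff there is a club $C$ such that $(L_{\omega_1}[r],\in,r)\models\varphi(\alpha,\beta)$ for all relevant pairs from $C$. Player II wins iff the same holds with $\neg\varphi$. Every club contains a relevant pair, so at most one player wins a given run.

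\begin{fact}[Neeman \cite{Neeman}]\label{neeman}
Suppose $0^W$ exists. Then one of the players has a winning strategy in $G(\vec S,\varphi)$. Which one is decided by the truth value in $0^W$ of a sentence obtained recursively from $\varphi$. In particular, the winner is the same in any two transitive models of $\zfc$ with the same $0^W$, whatever the choice of $\vec S$.
\end{fact}

\begin{observation}\label{sharp}
If $r:\omega_1\to\omega$ has a sharp, then there is a club $C\subseteq\omega_1$ such that $L_\beta[r\restriction\alpha]\equiv L[r]$ for all $\alpha<\beta$ in $C$.
\end{observation}
\begin{proof}
Take a continuous $\in$-chain of countable elementary submodels $N$ of a large $H(\theta)$, all containing $r$, and let $C$ consist of the ordinals $N\cap\omega_1$. If $\alpha=N\cap\omega_1$, then the collapse of $N$ sends $r^\#$ to $(r\restriction\alpha)^\#$. So $L[r\restriction\alpha]\equiv L[r]$. Each later model in the chain contains $r\restriction\alpha$, so each later $\beta\in C$ is a Silver indiscernible for $L[r\restriction\alpha]$.
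\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\psi$ be the sentence ``$V$ is a determinacy extension'', and let $\varphi(\alpha,\beta)$ say that $L_\beta[r\restriction\alpha]\models\neg\psi$. By Observation~\ref{sharp}, in any model where all subsets of $\omega_1$ have sharps, a run $r$ of $G(\vec S,\varphi)$ is won by II if $L[r]\models\psi$, and by I otherwise. This applies both to $V$ and to the model $W$ of Proposition~\ref{W}.

We claim that I has no winning strategy in $W$. Work there, and let $\sigma$ be a strategy for I. By $\ch$, it is coded by a subset of $\omega_1$. So $\sigma$ belongs to a determinacy extension $L(B,\R)[G]$. This model is $L[Y]$, where $Y\subseteq\omega_1$ codes the generic enumeration of $\R$ and the preimage of $B$ under it. Let II play the characteristic function of $Y$ against $\sigma$, and let $r$ be the resulting run. Then $r\in L[Y]$ and $Y\in L[r]$. So $L[r]=L(B,\R)[G]\models\psi$, and $\sigma$ loses.

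By Propositions \ref{zeroW} and \ref{W}, the models $V$ and $W$ have the same $0^W$. By Fact~\ref{neeman}, II has a winning strategy in $W$, and therefore has a winning strategy $\tau$ in $V$.

Now work in $V$. Using $\ch$, choose $X_0\subseteq\omega_1$ with $H(\omega_1)\cup\{\tau\}\subseteq L[X_0]$. Suppose $X\subseteq\omega_1$ and $X_0\in L[X]$. Let I play the characteristic function of $X$ against $\tau$, and let $r$ be the run. Then $L[r]=L[X]$, so $L[X]\models\psi$. As $L[X]$ contains all the reals, it is a determinacy extension in the sense of $V$.

Finally, every subset of $\omega_1$, and by $\ch$ every set of reals, belongs to $L[X]$ for some such $X$.
\end{proof}

\section{Questions}

\subsection{How strong is the conclusion?}

The Inversion Theorem produces many models of determinacy from $0^W$ and a derived model. We do not know whether $0^W$ can be recovered from them.

\begin{question}
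Suppose every subset of $\omega_1$ has a sharp and belongs to a determinacy extension. Must $0^W$ exist?
\end{question}

\subsection{Is the ground model unique?}

The proof gives no description of $B$ in terms of $X$.

\begin{question}
Assume $\ch$ and that there is a measurable Woodin cardinal. Is it true for a cone of $X\subseteq\omega_1$ that $L[X]$ is a $\Col(\omega_1,\R)$-generic extension of only one determinacy model?
\end{question}

\end{document}
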